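\documentclass[a4paper,12pt]{amsart}
\usepackage[top=1.5in, bottom=1in, left=0.9in, right=0.9in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{lemma}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{\bf Remark}
\newtheorem{Notation}[thm]{\bf Notation}
\newtheorem{question}[thm]{\bf Question}
\newtheorem{example}[thm]{\bf Example}
\numberwithin{equation}{section}

\newcommand{\HH}[3]{\operatorname{H}^{#1}_{#2}(#3)}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\indeg}{indeg}
\DeclareMathOperator{\topdeg}{topdeg}
\def\ls{\leqslant}
\def\gs{\geqslant}
\def\fm{\mathfrak{m}}
\def\fq{\mathfrak{q}}
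\def\ba{\mathbf{a}}
\def\be{\mathbf{e}}
\def\bt{\mathbf{t}}
\def\by{\mathbf{y}}
\def\bZ{\mathbf{Z}}
\def\ZZ{\mathbb Z}
\def\NN{\mathbb N}
\def\QQ{\mathbb Q}
\def\PP{\mathbb P}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cW{\mathcal W}

\begin{document}

\title{On the possible asymptotic behavior of local cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a polynomial ring over a field, $\fm$ its irrelevant maximal ideal, and $I$ a homogeneous ideal for which the modules $\{\HH{i}{\fm}{R/I^n}\}_{n\gs 1}$ have finite length. We determine all the sequences that occur as the lengths of such modules, and all those that occur as their lowest degrees. The lengths are exactly the dimensions of the kernels of sequences of matrices that can be computed with $O(\log n)$ bits of memory, and the lowest degrees have a similar description. In particular, every integer sequence that is computable with this much memory and bounded above by a linear function is a sequence of lowest degrees. Our method also applies to the Riemann--Roch problem. In characteristic zero we describe, up to polynomials, all the functions $h^0(X,L^n)$, and we show that nef and big line bundles on smooth rational varieties already produce all of them.
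\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a standard graded polynomial ring over a field $k$, $\fm$ its irrelevant maximal ideal, and $I$ a homogeneous $R$-ideal. When the local cohomology modules $\{\HH{i}{\fm}{R/I^n}\}_{n\gs 1}$ have finite length, they give rise to two sequences of numbers: their lengths and their lowest degrees. The goal of this paper is to determine exactly which sequences arise in this way.

We begin with some notation. We write $\lambda(M)$ for the length of a module $M$. If $M$ is graded, $M^\vee$ is its graded $k$-dual and
$$\indeg M=\inf\{j\mid M_j\neq 0\},\qquad \topdeg M=\sup\{j\mid M_j\neq 0\},$$
where $\inf\emptyset=\infty$ and $\sup\emptyset=-\infty$. The regularity of $I^n$ is eventually linear (\cite{CHT}, \cite{Kod}), so $\topdeg\HH{i}{\fm}{R/I^n}$ is bounded above by a linear function of $n$. Dao and Monta\~no asked whether the other end of these modules is as well behaved.

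\begin{question}[{\cite[1.1]{DM2}}]\label{motivQ}
Suppose $\HH{i}{\fm}{R/I^n}$ has finite length for $n\gg0$.
\begin{enumerate}
\item Is $\indeg\HH{i}{\fm}{R/I^n}$ bounded below by a linear function of $n$?
\item If it is, does $\frac1n\indeg\HH{i}{\fm}{R/I^n}$ converge?
\end{enumerate}
\end{question}

They raised parallel questions about the lengths in \cite[1.1]{DM1}. Part (1) holds when $\Proj R/I$ is an equidimensional local complete intersection and $i<\dim R/I$ (\cite[1.2]{BBLSZ2}, see also \cite[2.6]{DM2} and \cite{Zha}). In that case it is an asymptotic form of the Kodaira vanishing theorem for thickenings of \cite{BBLSZ1}. For monomial ideals the lengths are eventually quasi-polynomial (\cite[3.8]{DM1}), and for arbitrary ideals both sequences grow at most polynomially (\cite[3.1, 3.2]{DM2}). In the opposite direction, the lengths can have an irrational growth rate (\cite{CHST}), and the graded components of local cohomology can vanish in periodic and in non-periodic patterns (\cite{CH}, \cite{CCHS}).

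Behind these questions lies the problem of finding the laws that the two sequences obey. We show that the only laws are of a computational nature. To state this we need three definitions.

A function of finitely many integers is {\it computable in linear space} if a Turing machine evaluates it on a tape whose length, output included, is linear in the number of binary digits of the input. Informally, one may use a fixed number of integer variables of size polynomial in the input, with no limit on time. Such functions are polynomially bounded. Examples are Euler's function, the $n$th prime, and the number of solutions of a given Diophantine equation in a box of side $n$.

A family $\{\Psi_n\}$ of matrices over $k$, indexed by one or several integers, is {\it uniform} if all its entries lie in a finite subset of $k$, and both the size of $\Psi_n$ and its $(x,y)$ entry are computable in linear space, from $n$ and from $(n,x,y)$ respectively. A {\it nullity function} is a function of the form
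$$n\longmapsto \dim_k\ker\Psi_n$$
with $\{\Psi_n\}$ uniform. Using zero matrices, we see that every $\NN$-valued function computable in linear space is a nullity function. The following is our main result (Theorem \ref{classification}).

\begin{thm}\label{MainT1}
Let $k$ be any field. Let $(R,I,i)$ range over all triples, with $R$ a polynomial ring over $k$ and $I$ homogeneous, such that $\HH{i}{\fm}{R/I^n}$ has finite length for every $n\gs 1$.
\begin{enumerate}
\item The functions $n\mapsto\lambda(\HH{i}{\fm}{R/I^n})$ are precisely the nullity functions.
\item The functions $n\mapsto\indeg\HH{i}{\fm}{R/I^n}$ are precisely those of the form
$$n\longmapsto cn-\sup\{j\mid 0\ls j\ls (n+1)^c,\ h(n,j)\neq 0\},$$
where $c\in\NN$ and $h$ is a nullity function.
\end{enumerate}
\end{thm}

In particular, every integer sequence that is computable in linear space and bounded above by a linear function is a sequence of lowest degrees, with no exceptional terms (Corollary \ref{computable}). For instance, there is an ideal with $\indeg\HH{i}{\fm}{R/I^n}$ equal to minus the $n$th prime, and one with $\HH{i}{\fm}{R/I^n}\neq0$ exactly when $n$ and $n+2$ are both prime. Negative answers to both parts of Question \ref{motivQ} are special cases. Our ideals are far from reduced, and the number of variables depends on the sequence. For depth functions of ordinary and symbolic powers, realization theorems in a similar spirit were proved in \cite{HNTT} and \cite{NT}; the functions realized there are eventually constant or eventually periodic.

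The geometric counterpart of our problem is the {\it Riemann--Roch problem}, which asks for the nature of the function $h^0(X,L^n)$ attached to a line bundle $L$ on a projective variety $X$. For an effective divisor on a smooth surface in characteristic zero, this function is eventually a polynomial plus a periodic function, by work of Zariski \cite{Zar} and of Cutkosky and Srinivas \cite{CS}. It is also shown in \cite{CS} that this fails for threefolds. We describe what happens when the dimension is unrestricted (Theorem \ref{RR}).

\begin{thm}\label{MainT2}
Let $k$ be a field that is not algebraic over a finite field. For every line bundle $L$ on a projective $k$-scheme $X$, the function $h^0(X,L^n)$ is a nullity function. Conversely, for every nullity function $f$ there exist a smooth projective rational variety $X$ of Picard number three, a nef and big line bundle $L$ on $X$, and a polynomial $P$ such that
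$$h^0(X,L^n)=P(n)+f(n)\qquad\text{for } n\gg 0.$$
\end{thm}

As a consequence, the lengths of $\HH{0}{\fm}{R/I^n}$ also realize every nullity function up to a polynomial, with $R$ the coordinate ring of a smooth variety and $I$ defining a smooth divisor (Corollary \ref{epsilon}).

In Section \ref{systemSec} we show that the kernels of a uniform sequence of matrices are the spaces of sections $\HH{0}{}{Y,\cG\otimes L^n}$ of the twists of a single coherent sheaf. The key point is that a counter machine can be simulated by linear equations between polynomials, provided some of the unknown polynomials are required to omit a variable, and that this requirement can be imposed by a sheaf. Counter machines entered commutative algebra with the work of Mayr and Meyer \cite{MM}, and Anick \cite{Ani} encoded Diophantine equations in Hilbert series of noncommutative algebras. Our encoding is different from theirs.

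In Section \ref{idealSec} we pass from sheaves to powers of ideals and prove a realization theorem for whole modules. The idea of transferring sheaf cohomology to bigraded modules and Rees algebras comes from \cite{CHST}, \cite{CH}, and \cite{CCHS}. Section \ref{classSec} completes the proof of Theorem \ref{MainT1}, using the polynomial bound of \cite{DM2} and rank algorithms of Mulmuley and Chistov. Section \ref{RRSec} treats the Riemann--Roch problem. There we follow \cite{Zar} and \cite{CS} in using line bundles of infinite order and projective bundles.

\section{Uniform Matrices and Global Sections}\label{systemSec}

In this section we describe a uniform sequence of matrices by finitely many equations that do not depend on the index, and then we interpret these equations geometrically.

\begin{Notation}\label{counterNot}
Fix $r\gs1$. For $t\gs 1$ set $[0,t]=\{0,\ldots,t\}$, and let $V_t$ be the space of functions $[0,t]^r\to k$. Let $\be_1,\ldots,\be_r$ be the standard basis of $\ZZ^r$. We define operators $\sigma_i^{\pm}$ on $V_t$ by
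$$(\sigma_i^{\pm}v)(\ba)=v(\ba\pm\be_i),$$
where $v$ is taken to be zero outside $[0,t]^r$. The operators $\pi_i=1-\sigma_i^-\sigma_i^+$ and $\pi_i'=1-\sigma_i^+\sigma_i^-$ are multiplication by the characteristic functions of $\{a_i=0\}$ and $\{a_i=t\}$.

A {\it counter system} is a finite list of equations in finitely many unknowns $v_1,v_2,\ldots$, each of the form $v_j=\sigma_i^{\pm}v_l$ or $\sum_j c_jv_j=0$ with $c_j\in k$. It can be solved in $V_t$ for every $t$.

A sequence $\Theta=\{\Theta_t\}_{t\gs1}$ of operators on the spaces $V_t$ is {\it definable} if there is a counter system with two marked unknowns $v,v'$ and the following property: for every $t$, each value of $v$ extends to exactly one solution, and in this solution $v'=\Theta_tv$.
\end{Notation}

The $\sigma_i^{\pm}$ are definable, and so are linear combinations and compositions of definable operators. If $\Theta$ is definable and every $\Theta_t$ is invertible, then $\Theta^{-1}$ is definable, by exchanging $v$ and $v'$.

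\begin{lemma}\label{machine}
Let $g_t$ be a partially defined map from $[0,t]^l$ to itself, for each $t\gs1$. Assume that, given $(t,\ba)$, one can decide in linear space whether $g_t(\ba)$ is defined and compute it if so. For $r\gs l$ and $v\in V_t$, set
$$(g^*v)(\ba,\mathbf 0)=v(g_t(\ba),\mathbf 0)\quad\text{if $g_t(\ba)$ is defined},$$
and let $g^*v$ vanish at all other points of $[0,t]^r$. Then $g^*$ is definable for every $r\gg0$.
\end{lemma}
\begin{proof}
A {\it counter machine} has finitely many states and $r$ counters with values in $[0,t]$. In one step it tests which counters equal $0$ and which equal $t$. According to the outcome and to its state, it then passes to a new state and changes at most one counter by $\pm1$, staying within $[0,t]$. Its program does not depend on $t$. A {\it configuration} consists of a state and the values of the counters.

We recall the classical simulation of Turing machines by counter machines (\cite{Min}, \cite{FMR}). A block of $s$ counters, read as digits in base $t+1$, is a register for the integers below $(t+1)^s$. The machine can increase and decrease a register and test it for zero. Hence, with a few auxiliary registers, it can add, multiply, and divide, and it obtains the number $t$ by counting. For $s$ large, a tape of length $O(\log(t+1))$ is coded by two registers, which hold the words on the two sides of the head. A step of a Turing machine then amounts to multiplications and divisions by a constant. Therefore there is a counter machine which, started in its initial state with counters $(\ba,\mathbf 0)$, accepts with counters $(g_t(\ba),\mathbf 0)$ if $g_t(\ba)$ is defined, and rejects otherwise.

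We modify this machine so that it halts from {\it every} configuration. Choose $s'$ such that the machine has fewer than $(t+1)^{s'}$ configurations for all $t\gs1$, and add a register of $s'$ counters as a clock. After each original step the new machine increases the clock by one, and it rejects on overflow. Before accepting it resets the clock to zero. The new machine always halts. A halting run of the old machine never repeats a configuration, so the output on $(\ba,\mathbf 0)$ is unchanged. We may also add any number of unused counters.

Now take an unknown $w_q$ for each state $q$. We impose $w_{\rm accept}=v$, $w_{\rm reject}=0$, and for every other state
$$w_q=\sum_\tau \chi_\tau\,\sigma_{q,\tau}\,w_{q(\tau)}.$$
Here $\tau$ runs over the outcomes of the tests, $q(\tau)$ is the next state, and $\sigma_{q,\tau}\in\{1,\sigma_i^{\pm}\}$ is the prescribed move. The operator $\chi_\tau$ is multiplication by the characteristic function of the outcome $\tau$, so it is a polynomial in the $\pi_i$ and $\pi_i'$. Naming the intermediate terms turns these equations into a counter system.

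The equations say that $w$ has the same value at a configuration and at its successor. Since every run halts, there is exactly one solution for each $v$: the value $w_q(\ba)$ is the value of $v$ at the final counters if the run from $(q,\ba)$ accepts, and it is zero otherwise. If $q_0$ is the initial state, then $g^*v=\pi_{l+1}\cdots\pi_r\,w_{q_0}$.
\end{proof}

Let $\{\Psi_t\}_{t\gs1}$ be a uniform sequence of matrices with $\rho(t)$ rows and $\kappa(t)$ columns. Choose $l\gs1$ such that $\rho(t),\kappa(t)\ls(t+1)^l$ for all $t$. Using digits in base $t+1$, we identify the integers $0\ls x<(t+1)^l$ with the points of $[0,t]^l$, and hence with points $(x,\mathbf 0)\in[0,t]^r$. This makes $k^{\rho(t)}$ and $k^{\kappa(t)}$ coordinate subspaces of $V_t$. We regard $\Psi_t$ as an operator on $V_t$ that ignores the coordinates outside $k^{\kappa(t)}$.

\begin{prop}\label{definable}
For every $r\gg0$, the sequence of operators $\{\Psi_t\}$ is definable.
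\end{prop}
\begin{proof}
For each of the finitely many nonzero entries $\alpha$, let $g_\alpha$ be the partial map $(x,y)\mapsto(y,0)$ of $[0,t]^l\times[0,t]^l$ that is defined when the $(x,y)$ entry of $\Psi_t$ exists and equals $\alpha$. Lemma \ref{machine} applies to $g_\alpha$. Since $\sigma_i^+$ is nilpotent, the operator $\pi_i(1-\sigma_i^+)^{-1}$ is definable. It sums a function over all values of the $i$th coordinate and places the result at $a_i=0$. Therefore
$$\Psi=\Big(\prod_{i=l+1}^{2l}\pi_i(1-\sigma_i^+)^{-1}\Big)\sum_\alpha\alpha\,g_\alpha^*,$$
and the right side is definable.
\end{proof}

We can now prove the main theorem of this section.

\begin{thm}\label{sections}
Let $p\gs0$, and let $\{\Psi^0_t\},\ldots,\{\Psi^p_t\}$ be uniform sequences of $\rho(t)\times\kappa(t)$ matrices. There exist a projective curve $C$, a projective morphism $Y\to C$ with $\dim Y>0$, a relatively ample line bundle $L$ on $Y$, and maps of coherent sheaves $\psi_1,\ldots,\psi_p:\cG\to\cG'$ on $Y$, such that for every $t\gs1$ the following hold.
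\begin{enumerate}
\item $\HH{0}{}{Y,L^t}=0$.
\item There are an isomorphism $\HH{0}{}{Y,\cG\otimes L^t}\cong\ker\Psi^0_t$ and an inclusion $k^{\rho(t)}\subseteq\HH{0}{}{Y,\cG'\otimes L^t}$ under which $\psi_j$ induces the restriction of $\Psi^j_t$, for $1\ls j\ls p$.
\end{enumerate}
If $k$ is not algebraic over a finite field, $L$ can be chosen nef.
\end{thm}
\begin{proof}
Take $l$ and $r$ large enough to apply Proposition \ref{definable} to all the $\Psi^j$ and to the identity matrices of size $\kappa(t)$. The latter give the projection $\Pi$ of $V_t$ onto $k^{\kappa(t)}$. The conditions
$$\Pi v=v,\qquad \Psi^0v=0,\qquad v_j=\Psi^jv\quad(1\ls j\ls p)$$
are thus expressed by a counter system whose solutions correspond bijectively to the vectors $v\in\ker\Psi_t^0$.

We rewrite this system in terms of polynomials. Let $S=k[T_1,T_1',\ldots,T_r,T_r']$ with $\deg T_i=\deg T_i'=\be_i$, and set $\bt=(t,\ldots,t)$. We identify $V_t$ with $S_\bt$ by
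$$v\longmapsto\sum_\ba v(\ba)\prod_i T_i^{a_i}(T_i')^{t-a_i}.$$
Every $u\in S_\bt$ can be written uniquely as $T_iw+w'$, with $w\in S_{\bt-\be_i}$ and with $w'\in S_\bt$ not involving $T_i$. Then $\sigma_i^+u=T_i'w$. We may therefore replace each equation $u'=\sigma_i^+u$ by
\begin{equation}\label{division}
u=T_iw+w',\qquad u'=T_i'w,
\end{equation}
where $w$ and $w'$ are new unknowns and $w'$ is required to omit $T_i$. Exchanging $T_i$ and $T_i'$, we treat $\sigma_i^-$ in the same way. This does not change the space of solutions.

Next we construct $Y$. Let $\Gamma$ be an integral projective curve with a smooth rational point $o$ and a line bundle $\cP$ such that $\HH{0}{}{\Gamma,\cP^a}=0$ for all $a\gs1$. We can always take $\Gamma=\PP^1$ and $\cP=\cO(-1)$. If $k$ is not algebraic over a finite field, we take instead the nodal cubic obtained from $\PP^1$ by identifying $0$ and $\infty$. In this case $\cP$ is the line bundle of degree zero obtained by gluing the trivial bundle along an element of infinite order of $k^*$. We fix a basis of the fiber of $\cP$ at $o$.

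Index the factors of $\Gamma^{2r}$ by the variables $T$ of $S$. Let $\Gamma_T\cong\Gamma$ be the $T$-axis through the point $(o,\ldots,o)$, and let $C$ be the reduced union of these axes. Let $\cP_T$ be the pullback of $\cP$ to $C$ by the $T$th projection. It restricts to $\cP$ on $\Gamma_T$ and to the trivial bundle on the other axes. Set
$$Y=\PP(\cP_{T_1}\oplus\cP_{T_1'})\times_C\cdots\times_C\PP(\cP_{T_r}\oplus\cP_{T_r'}),\qquad L=\cO_Y(1,\ldots,1),$$
where $\PP(-)=\Proj\Sym(-)$. If $\deg\cP=0$, the bundles $\cP_{T_i}\oplus\cP_{T_i'}$ are nef, and hence so is $L$.

Let $Y_o\cong(\PP^1)^r$ be the fiber over $(o,\ldots,o)$, and let $Y_T$ be the preimage of $\Gamma_T$. We have $\HH{0}{}{Y_o,L^t}=S_\bt$ and $\HH{0}{}{Y_o,L^t(-\be_i)}=S_{\bt-\be_i}$. Moreover,
$$\HH{0}{}{Y_T,L^t}=\bigoplus_{\mu}\HH{0}{}{\Gamma,\cP^{\deg_T\mu}},$$
where $\mu$ runs over the monomials of $S_\bt$. Hence restriction to $Y_o$ maps $\HH{0}{}{Y_T,L^t}$ isomorphically onto the space of polynomials in $S_\bt$ that omit $T$. A section of $L^t$ on $Y$ restricts on $Y_o$ to a polynomial that omits every variable, hence to zero. It then vanishes on each $Y_T$, which proves (1).

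Finally, let $\cG^0$ be a direct sum with one summand for each unknown. The summand is $\cO_{Y_o}$ for an unknown of the counter system, $\cO_{Y_o}(-\be_i)$ for an unknown $w$ as in \eqref{division}, and $\cO_{Y_T}$ for an unknown that must omit $T$. Each equation defines a map $\cG^0\to\cO_{Y_o}$ whose components are scalars, multiplications by variables, and restrictions to $Y_o$. Let $\cG$ be the intersection of the kernels of these maps. By left exactness, $\HH{0}{}{Y,\cG\otimes L^t}$ is the space of solutions. Part (2) follows with $\cG'=\cO_{Y_o}$ and with $\psi_j$ the projection onto the summand of $v_j$.
\end{proof}

\section{Realization by Powers of Ideals}\label{idealSec}

The purpose of this section is to turn the spaces of sections in Theorem \ref{sections} into local cohomology modules of powers of an ideal, without introducing any extra cohomology.

\begin{Notation}
If $B$ is a standard graded polynomial ring and $\by$ is a finite set of new variables, we give $B[\by]$ the bigrading in which $B$ lies in degrees $(*,0)$ and the variables $\by$ have degree $(0,1)$. For a bigraded $B[\by]$-module $N$, we write $N_t$ for the graded $B$-module $\oplus_jN_{(j,t)}$. Vector spaces are regarded as concentrated in degree zero.
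\end{Notation}

Local cohomology sees all the twists of a sheaf at once. The first lemma isolates one of them.

\begin{lemma}\label{filter}
Let $L$ be a line bundle on a projective $k$-scheme $Y$ of positive dimension. There exist a polynomial ring $B_0$ with irrelevant ideal $\fm_0$, an integer $2\ls i_0\ls\dim B_0-2$, and a $k$-linear functor $\cG\mapsto N(\cG)$ from coherent sheaves on $Y$ to finitely generated bigraded $B_0[\by]$-modules such that, for all $t\gs0$ and naturally in $\cG$,
$$\HH{i_0}{\fm_0}{N(\cG)_t}\cong\HH{0}{}{Y,\cG\otimes L^t}(t)\qquad\text{and}\qquad\HH{i_0-1}{\fm_0}{N(\cG)_t}=0.$$
\end{lemma}
\begin{proof}
Set $l=\dim Y+2$ and $\Omega=\Omega^l_{\PP^{l+1}}$. By Bott's formula, which holds in every characteristic, the twists $\Omega(u)$ have cohomology only in degrees $0$, $l$, and $l+1$. Moreover, $\HH{l}{}{\PP^{l+1},\Omega(u)}$ is $k$ for $u=0$ and is zero otherwise.

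Choose a very ample line bundle $H$ on $Y$ such that $L\otimes H$ is globally generated. On $W=Y\times\PP^{l+1}$ consider $H_1=H\boxtimes\cO(1)$ and $H_2=(L\otimes H)\boxtimes\cO(1)$. Let $B_0=\Sym\HH{0}{}{W,H_1}$, let $\by$ be a basis of $\HH{0}{}{W,H_2}$, and define
$$N(\cG)=\bigoplus_{j,t\gs0}\HH{0}{}{W,(\cG\boxtimes\Omega)\otimes H_1^j\otimes H_2^t}.$$
Since $H_1$ and $H_2$ are globally generated, the total space of $H_1^{-1}\oplus H_2^{-1}$ is proper over $\Spec B_0[\by]$. Hence $N(\cG)$ is finitely generated. Since $H_1$ is very ample, for $q\gs1$ and $j\in\ZZ$ we have
$$\HH{q+1}{\fm_0}{N(\cG)_t}_j\cong\HH{q}{}{W,(\cG\otimes L^t\otimes H^{j+t})\boxtimes\Omega(j+t)}.$$
Let $q$ be $l-1$ or $l$. As $q>\dim Y$, the K\"unneth formula shows that the right side vanishes unless $q=l$ and $j=-t$, in which case it is $\HH{0}{}{Y,\cG\otimes L^t}$. We take $i_0=l+1$, and note that $\dim B_0\gs2(l+2)$.
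\end{proof}

The second lemma places an arbitrary bigraded module between the powers of an ideal and the powers of a linear ideal.

\begin{lemma}\label{toIdeal}
Let $B$ be a polynomial ring of dimension $d$ with irrelevant ideal $\fm_B$, let $N$ be a finitely generated bigraded $B[\by]$-module, and let $2\ls i\ls d-2$. There exist $a,b_0\in\NN$ with the following property. For all integers $b\gs b_0$ and $q,c\gs0$, there are a polynomial ring $R\supseteq B$ and a homogeneous $R$-ideal $I$ such that, as graded $B$-modules,
$$\HH{i}{\fm}{R/I^n}\cong\HH{i}{\fm_B}{N_{(2n+1)b}}\big(a-q-(2b+c)n\big)\qquad\text{for every }n\gs1.$$
\end{lemma}
\begin{proof}
Let $a\gs0$ bound the first degrees of a set of generators of $N$. We replace $N$ by its submodule $\oplus_{j\gs a}N_{(j,*)}$. The quotient is killed by a power of $\fm_B$ and $i\gs2$, so the $i$th local cohomology is unchanged. Now all the generators of $N$ have first degree $a$.

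Let $b_0\gs2$ bound the $\by$-degrees of the generators and relations of $N$, and let $b\gs b_0$. Truncate a presentation of $N$ in $\by$-degrees at least $b+1$. Since the powers of $(\by)$ have linear presentations, we obtain a free module $F=\oplus_jB[\by]Z_j$, with generators of degree $(0,0)$, and a submodule $K$ generated in $\by$-degrees at most one, such that
$$(F/K)_u\cong N_{u+b+1}(a)\qquad\text{for } u\gs0.$$
Let $x$ be a variable of $B$, and set $K'=x^qK\cong K(-q,0)$. As $F_u$ is free over $B$ and $i+1<d$, we have
\begin{equation}\label{shift}
\HH{i}{\fm_B}{(F/K')_u}\cong\HH{i+1}{\fm_B}{K_u}(-q)\cong\HH{i}{\fm_B}{N_{u+b+1}}(a-q).
\end{equation}

We now regard $\bZ=\{Z_j\}$ as variables, and give $R=B[\by,\bZ]$ the standard grading. Then $F$ is the part of $R$ that is linear in $\bZ$. Set $e=2b\gs4$, $\fq=(\by,\bZ)$, and
$$J=(\by)^e+K'_{e-1}R+(\bZ)^2\fq^{e-2}.$$
This ideal is homogeneous, and it is also homogeneous for the $\by$-degree and for the $\bZ$-degree.

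\medskip
\noindent{\it {\bf Claim:} For $n\gs1$ we have $J^n\subseteq\fq^{en}$ and $\fq^{en}/J^n\cong(F/K')_{en-1}(-en)$.}
\medskip

The inclusion is clear. Every integer $j\neq1$ with $0\ls j\ls en$ is a sum of $n$ elements of $\{0,2,3,\ldots,e\}$. To see this, divide $j$ by $e$, and if the remainder is $1$ replace $e+1$ by $(e-1)+2$. Hence $J^n$ contains every monomial in $\by,\bZ$ of degree $en$ whose $\bZ$-degree is not $1$. Every monomial in $\by,\bZ$ of degree $en+1$ is a multiple of one of these, so $\fq^{en+1}\subseteq J^n$. It remains to look at $\by$-degree $en-1$ and $\bZ$-degree $1$. There $J^n$ equals $K'_{e-1}\cdot B[\by]_{e(n-1)}$, which is $K'_{en-1}$ because $K'$ is generated in $\by$-degrees at most one. This proves the claim.

The module $R/\fq^{en}$ is free of finite rank over $B$, so its local cohomology vanishes in degrees less than $d$. Hence $\HH{i}{\fm}{R/J^n}\cong\HH{i}{\fm_B}{\fq^{en}/J^n}$. By the claim and \eqref{shift}, this module is $\HH{i}{\fm_B}{N_{en+b}}(a-q-en)$.

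Finally, set $I=x^cJ$. Then $I^n\cong J^n(-cn)$. Since $i+1<\dim R$, we obtain
$$\HH{i}{\fm}{R/I^n}\cong\HH{i+1}{\fm}{J^n}(-cn)\cong\HH{i}{\fm}{R/J^n}(-cn),$$
as desired.
\end{proof}

We are ready for the realization theorem. It does not require the modules to have finite length.

\begin{thm}\label{realization}
Let $A=k[z_1,\ldots,z_p]$ with $p\gs0$, and let $\{\Psi^0_n\},\ldots,\{\Psi^p_n\}$ be uniform sequences of $\rho(n)\times\kappa(n)$ matrices. Let $M_n$ be the quotient of $A^{\kappa(n)}$ by the rows of $\Psi^0_n$ and the rows of $z_1\Psi^1_n+\cdots+z_p\Psi^p_n$. For every $c\in\NN$ there exist a polynomial ring $R\supseteq A$, a homogeneous $R$-ideal $I$, and an integer $i$ such that, as graded $A$-modules,
$$\HH{i}{\fm}{R/I^n}\cong M_n^\vee(-cn)\qquad\text{for every }n\gs1.$$
\end{thm}
\begin{proof}
Lemma \ref{toIdeal} only sees the indices $(2n+1)b$, where $b$ is not known in advance, so we first reindex. For $t\gs1$, let $2\nu(t)+1$ be the largest odd divisor of $t$. Let the $\Psi^j_0$ be empty matrices, and set $M_0=0$. The sequences $\{\Psi^j_{\nu(t)}\}_{t\gs1}$ are uniform. We apply Theorem \ref{sections} to them, and then Lemma \ref{filter} to the resulting pair $(Y,L)$.

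Set $B=B_0\otimes_kA$ and $i=i_0+p$, so that $2\ls i\ls\dim B-2$. Consider the map of bigraded $B[\by]$-modules
$$\psi=\sum_jz_jN(\psi_j):\ N'=N(\cG)\otimes_kA\longrightarrow N''=N(\cG')\otimes_kA(1).$$
The only nonzero local cohomology module of $A$ is the $p$th one, which is $A^\vee(p)$. By the K\"unneth formula, $\HH{i-1}{\fm_B}{N''_t}=0$. Moreover, up to the shift $(t+p)$, the kernel of the map induced by $\psi$ on $\HH{i}{\fm_B}{N'_t}$ is
$$\Big\{v\in\ker\Psi^0_{\nu(t)}\otimes_kA^\vee\ \Big|\ \sum_jz_j\Psi^j_{\nu(t)}v=0\Big\}=\operatorname{Hom}_A(M_{\nu(t)},A^\vee)=M_{\nu(t)}^\vee.$$
Choose a surjection $G\to N''$ from a finitely generated bigraded free module, and let $N$ be the kernel of $N'\oplus G\to N''$. Each $G_t$ is free over $B$, so $\HH{i}{\fm_B}{G_t}=0$. The long exact sequence of local cohomology gives
$$\HH{i}{\fm_B}{N_t}\cong M_{\nu(t)}^\vee(t+p)\qquad\text{for }t\gs1.$$
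We apply Lemma \ref{toIdeal} to $N$, with $b\gs b_0$ a power of $2$ and $q=a+b+p$. For $t=(2n+1)b$ we have $\nu(t)=n$, and the total shift is $t+p+a-q-(2b+c)n=-cn$.
\end{proof}

\section{Classification of Lengths and Lowest Degrees}\label{classSec}

In this section we prove Theorem \ref{MainT1}. We use freely that transposes and Kronecker products of uniform families are uniform. If $\{\Psi_{n,j}\}$ is uniform and $g$ is computable in linear space, the block diagonal matrices $\oplus_{0\ls j<g(n)}\Psi_{n,j}$ are also uniform, since a row or column can be located by adding up the sizes of the blocks one at a time. Consequently, if $h$ is a nullity function, so is $\sum_{0\ls j<g(n)}h(n,j)$.

We first show that the homology of a uniform complex is measured by a nullity function. Over $\QQ$ it suffices to intersect the kernel of one map with the kernel of the transpose of the other. The next lemma works over every field. Its proof combines Mulmuley's rank criterion \cite{Mul} with Chistov's way of computing determinants \cite{Chi}.

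\begin{lemma}\label{homology}
Let $U_n'\xrightarrow{\Phi'_n}U_n\xrightarrow{\Phi_n}U_n''$ be complexes of vector spaces given by uniform families of matrices. Then the dimension of the homology at $U_n$ is a nullity function.
\end{lemma}
\begin{proof}
Set $\Psi_n=\Phi'_n\oplus\Phi_n$. The homology has dimension $\dim U_n-\rank\Psi_n$, which is the number of integers $0\ls u<\dim U_n$ with $\rank\Psi_n\ls u$. It is thus enough to show that the characteristic function of the condition $\rank\Psi_n\ls u$ is a nullity function of $(n,u)$.

Let $s$ be the size of the symmetric matrix $\Sigma=\left(\begin{smallmatrix}0&\Psi_n\\ \Psi_n^{\rm T}&0\end{smallmatrix}\right)$; we may assume $s\gs1$. Let $x$ and $\mu$ be variables, and set $E=\operatorname{diag}(1,x,\ldots,x^{s-1})\Sigma$. By \cite{Mul}, the multiplicity of zero as a root of the characteristic polynomial of $E$ is $s-\rank\Sigma$. In other words, $\Delta=\det(1-\mu E)$ has degree $2\rank\Psi_n$ in $\mu$. Its degree in $x$ is less than $s^2$, so we lose nothing by computing it in $\Lambda=k[\mu,x]/(\mu^{s+1},x^{s^2})$.

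Let $E_j$ be the upper left $j\times j$ submatrix of $E$. Set $\Delta_0=1$ and $\Delta_j=\det(1-\mu E_j)$; these are units of $\Lambda$. Consider unknowns $y_0\in k$, $y_j\in\Lambda$, and $w_j\in\Lambda^j$ for $1\ls j\ls s$, subject to
$$(1-\mu E_j)w_j=(0,\ldots,0,y_j)^{\rm T},\qquad (w_j)_j=y_{j-1}.$$
The first equation determines $w_j$, and Cramer's rule gives $(w_j)_j=y_j\Delta_{j-1}/\Delta_j$. Hence each $y_0$ extends to exactly one solution, and in it $y_s=y_0\Delta$. We add the equations stating that the coefficients in $y_s$ of the monomials $\mu^ax^b$ with $a>2u$ vanish. The space of solutions now has dimension one if $\rank\Psi_n\ls u$, and zero otherwise.

In the monomial basis of $\Lambda$, this is a $k$-linear system of polynomial size. Each coefficient is $0$, $\pm1$, or an entry of $-\Psi_n$, and the indices of the equation and of the unknown tell which one in linear space. So the system is uniform.
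\end{proof}

\begin{prop}\label{upper}
Let $k$ be any field.
\begin{enumerate}
\item If $I$ is a homogeneous ideal of $R=k[x_1,\ldots,x_d]$ and $i\ls d-2$, then $\dim_k\HH{i}{\fm}{R/I^n}_j$ is a nullity function of $(n,j)$.
\item If $L$ is a line bundle on a projective $k$-scheme $X$, then $h^i(X,L^n)$ is a nullity function of $n\gs1$ for every $i$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), let $f_1,\ldots,f_s$ be homogeneous generators of $I$. Let $G_\bullet$ be a finite bigraded free resolution of the Rees algebra $\oplus_nI^n$ over $R[y_1,\ldots,y_s]$, where $\deg y_l=(\deg f_l,1)$. Its $n$th strand is a free resolution of $I^n$ over $R$. Therefore $\HH{i}{\fm}{R/I^n}\cong\HH{i+1}{\fm}{I^n}$ is the homology of the $n$th strand of $G_\bullet\otimes_R\HH{d}{\fm}{R}$ in homological degree $d-i-1$.

In internal degree $j$, the terms of this complex have bases consisting of elements $\gamma\,\by^{\ba}\mathbf x^{-\mathbf b}$. Here $\gamma$ is a basis element of $G_\bullet$, and the exponents are of size $O(n+|j|)$ and satisfy two linear equations. These bases can be listed lexicographically in linear space. Each entry of a differential is zero or one of the finitely many coefficients that appear in the maps of $G_\bullet$, and it is found by subtracting exponent vectors. Lemma \ref{homology} now applies.

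For (2), choose a very ample $H$ with $L\otimes H$ very ample, and use these two bundles to embed $X$ in $\PP^a\times\PP^b$, with $a,b\gs1$, so that $L=\cO(1,-1)|_X$. Take a finite resolution of $\cO_X$ by sums of line bundles. For $n\gg0$, the twists of these line bundles by $\cO(n,-n)$ have cohomology only in degree $b$, with monomial bases as above. So the same argument applies for $n\gg0$. Changing finitely many matrices in a sequence preserves uniformity, which takes care of the remaining $n$.
\end{proof}

We now prove the main theorem of the paper.

\begin{thm}\label{classification}
Let $k$ be any field.
\begin{enumerate}
\item Let $I$ be a homogeneous ideal in a polynomial ring $R$ over $k$, and assume $\HH{i}{\fm}{R/I^n}$ has finite length for $n\gs n_0$, where $n_0\gs1$. There exist nullity functions $f(n)$ and $h(n,j)$ and an integer $c\in\NN$ such that, for $n\gs n_0$,
\begin{align}
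\lambda(\HH{i}{\fm}{R/I^n})&=f(n),\label{lengthEq}\\
\indeg\HH{i}{\fm}{R/I^n}&=cn-\sup\{j\mid 0\ls j\ls(n+1)^c,\ h(n,j)\neq0\}.\label{indegEq}
\end{align}
\item For every nullity function $f$ there exist $R$, $I$, and $i$ such that \eqref{lengthEq} holds for all $n\gs1$.
\item For every nullity function $h$ and every $c\in\NN$ there exist $R$, $I$, and $i$ such that $\HH{i}{\fm}{R/I^n}$ has finite length and \eqref{indegEq} holds for all $n\gs1$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Set $d=\dim R$. If $i\gs\max\{\dim R/I,1\}$, then the modules are zero by Grothendieck's vanishing and non-finiteness theorems. If $d\ls1$ the statement is immediate. So we may assume $d\gs2$, and that $i=0$ or $1\ls i<\dim R/I$. If $I=0$ the modules are then zero, and otherwise $i\ls d-2$.

For $1\ls i<\dim R/I$, by \cite[3.1]{DM2} there is an integer $s$ such that $\HH{i}{\fm}{R/I^n}$ vanishes in degrees below $-n^s$ for $n\gg0$. For $i=0$ this is trivial. Combining it with the linear bound on the regularity, we find $c$ such that, for all $n\gs n_0$, the module is concentrated in the degrees $cn-j$ with $0\ls j\ls(n+1)^c$. By Proposition \ref{upper}, $h(n,j)=\dim_k\HH{i}{\fm}{R/I^n}_{cn-j}$ is a nullity function. It satisfies \eqref{indegEq}, and $f(n)=\sum_{j=0}^{(n+1)^c}h(n,j)$ satisfies \eqref{lengthEq}.

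(2) This is Theorem \ref{realization} with $p=0$.

(3) Write $h(n,j)=\dim_k\ker\Psi_{n,j}$ with $\{\Psi_{n,j}\}$ uniform, and let $A=k[z_1,z_2]$. For $j\gs0$, the module
$$D_j=\big((z_1,z_2)^j/(z_1^{j+1},z_2^{j+1})\big)(j)$$
has finite length and $\topdeg D_j=j$. It has generators $g_0,\ldots,g_j$ of degree zero and linear relations
$$z_1g_0=0,\qquad z_2g_{u-1}=z_1g_u\quad(1\ls u\ls j),\qquad z_2g_j=0.$$
Set
$$M_n=\bigoplus_{j=0}^{(n+1)^c}(\ker\Psi_{n,j})^\vee\otimes_kD_j.$$
The $j$th summand is presented by the scalar relations $\Psi_{n,j}\otimes\operatorname{Id}_{j+1}$ and by copies of the linear relations of $D_j$. After we add zero rows to make the sizes agree, $M_n$ has the form required in Theorem \ref{realization}. We obtain an ideal such that $\HH{i}{\fm}{R/I^n}\cong M_n^\vee(-cn)$. This module has finite length, and its lowest degree is $cn-\topdeg M_n$, which is \eqref{indegEq}.
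\end{proof}

\begin{cor}\label{computable}
Let $k$ be any field.
\begin{enumerate}
\item Every function $\ZZ_{>0}\to\NN$ that is computable in linear space has the form $\lambda(\HH{i}{\fm}{R/I^n})$.
\item Let $\delta:\ZZ_{>0}\to\ZZ$ be computable in linear space. Then $\delta(n)=\indeg\HH{i}{\fm}{R/I^n}$ for some $R$, $I$, $i$ and all $n\gs1$ if and only if $\delta$ is bounded above by a linear function.
\item For every line bundle $L$ on a projective $k$-scheme $X$ and every $q$, the function $h^q(X,L^n)$ has the form $\lambda(\HH{i}{\fm}{R/I^n})$.
\end{enumerate}
\end{cor}
\begin{proof}
Parts (1) and (3) follow from Theorem \ref{classification} (2) and Proposition \ref{upper} (2). In (2), the condition is necessary by the linear bound on the regularity. Conversely, $\delta$ is polynomially bounded, so for $c$ large we have $0\ls cn-\delta(n)\ls(n+1)^c$ for all $n\gs1$. We apply Theorem \ref{classification} (3) to the characteristic function of the condition $j=cn-\delta(n)$.
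\end{proof}

The following examples show how little can be said about an arbitrary ideal.

\begin{example}
For each $s$ there is an ideal with $\indeg\HH{i}{\fm}{R/I^n}=-n^s$ for all $n$. Thus no exponent in the polynomial bound \cite[3.1]{DM2} works for all ideals. The lowest degree can also be $-\lfloor n^{3/2}\rfloor$, or $\lfloor\log_2n\rfloor$, or minus the $n$th prime. If we take $\delta(n)=2^{\lfloor\log_2n\rfloor}$, then part (1) of Question \ref{motivQ} holds, while the limit points of $\delta(n)/n$ fill the interval $[\frac12,1]$.
\end{example}

\begin{example}
There is an ideal such that $\HH{i}{\fm}{R/I^n}$ has length one if $n$ and $n+2$ are both prime, and is zero otherwise. For this ideal, the assertion that $\HH{i}{\fm}{R/I^n}=0$ for $n\gg0$ is the negation of the twin prime conjecture.
\end{example}

\begin{remark}
Theorem \ref{classification} also imposes restrictions. If $k$ is $\QQ$ or a finite field, Gaussian elimination evaluates any nullity function in time polynomial in $n$. By the time hierarchy theorem, there are computable sequences of zeros and ones that are not sequences of lengths.
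\end{remark}

\section{The Riemann--Roch Problem}\label{RRSec}

In this section we prove Theorem \ref{MainT2}. Theorem \ref{sections} realizes a nullity function by a sheaf on a reducible scheme, and our task is to move it to the powers of a line bundle on a smooth variety.

We use Fujita's vanishing theorem (\cite{Fuj}, \cite[1.4.35, 1.4.36]{Laz}). It states that for a coherent sheaf $\cF$ and an ample line bundle $H$ on a projective scheme over a field, there is $m_0$ such that $\cF\otimes H^m\otimes L$ has no higher cohomology for all $m\gs m_0$ and all nef line bundles $L$.

\begin{prop}\label{smoothing}
Let $L$ be a nef line bundle on a projective $k$-scheme $Y$. Assume that for every coherent sheaf $\cF$ we have $\HH{q}{}{Y,\cF\otimes L^n}=0$ for $q\gs2$ and $n\gg0$. Then there is a vector bundle $\cQ$ of rank at least two on a product of two projective spaces such that, on $X=\PP(\cQ)$, the line bundle $\cO_X(1)$ is nef and big and
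$$\HH{q}{}{X,\cO_X(n)}\cong\HH{q}{}{Y,L^n}\qquad\text{for }q\gs1\text{ and }n\gg0.$$
\end{prop}
\begin{proof}
As in Proposition \ref{upper}, embed $Y$ in $W=\PP^a\times\PP^b$ so that $L$ is the restriction of $\cL=\cO(1,-1)$. Choose a vector bundle $\cW$, of rank $w$ say, and a map $g:\cW\to\cO_W$ whose image is the ideal sheaf of $Y$. Let $\cK=\bigwedge^\bullet\cW$ be the Koszul complex of $g$. Its homology sheaves $\cH_j$ are coherent $\cO_Y$-modules, and $\cH_0=\cO_Y$.

By the theorems of Fujita and Serre, a high power $\cA$ of an ample line bundle on $W$ has the following properties, for all $j$ and all $l\gs1$.
\begin{enumerate}
\item[(a)] $\cH_j\otimes L^s\otimes\cA^l$ has no higher cohomology for $s\gs0$.
\item[(b)] $\bigwedge^j\cW\otimes\cL^s\otimes\cA^l$ has no higher cohomology for $0\ls s<w$.
\item[(c)] $(\cW\otimes\cL)^*\otimes\cA$ is globally generated.
\end{enumerate}
By (c) there is an inclusion $\cW\otimes\cL\to\cA^{\oplus m}$ as a subbundle, and we may take $m>w$. Together with $g\otimes\cL$, it gives an exact sequence of vector bundles
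$$0\to\cW\otimes\cL\to\cL\oplus\cA^{\oplus m}\to\cQ\to0,$$
with $\rank\cQ\gs2$. Let $\pi:X=\PP(\cQ)\to W$ be the projection.

For $n\gs0$ we have $\HH{q}{}{X,\cO_X(n)}=\HH{q}{}{W,\Sym^n\cQ}$. The bundle $\Sym^n\cQ$ is resolved by the Koszul complex with terms
$$\bigwedge^j(\cW\otimes\cL)\otimes\Sym^{n-j}(\cL\oplus\cA^{\oplus m})=\bigoplus_{l=0}^{n-j}\bigwedge^j\cW\otimes\cL^{n-l}\otimes\Sym^l(\cA^{\oplus m}).$$
The differential is the sum of a map induced by $g$, which preserves $l$, and a map that raises $l$ by one. So the complex is filtered by $l$. Its $l$th graded piece is a sum of copies of $\cK_{\ls n-l}\otimes\cL^{n-l}\otimes\cA^l$, where $\cK_{\ls s}$ consists of the terms $\bigwedge^j\cW$ with $j\ls s$.

For $l\gs1$ this piece has no hypercohomology in positive degrees. Indeed, if $n-l\gs w$, then $\cK_{\ls n-l}=\cK$ and we apply (a) to the homology sheaves; otherwise we apply (b) to the terms. The part with $l\gs1$ is a subcomplex, so for $q\gs1$ and $n\gs w$ we obtain
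$$\HH{q}{}{X,\cO_X(n)}\cong\mathbb H^q(W,\cK\otimes\cL^n).$$
By assumption, $\HH{q+j}{}{Y,\cH_j\otimes L^n}=0$ for $q,j\gs1$ and $n\gg0$. Hence the right side is $\HH{q}{}{Y,L^n}$ for $q\gs1$ and $n\gg0$.

It remains to check positivity. The $m$ maps $\cA\to\cQ$ give sections of $\cO_X(1)\otimes\pi^*\cA^{-1}$. The cokernel of $\cA^{\oplus m}\to\cQ$ is $\cL|_Y$, so the common zero locus of these sections is a copy of $Y$ on which $\cO_X(1)$ restricts to $L$. On a curve inside this locus, $\cO_X(1)$ has nonnegative degree because $L$ is nef. On any other curve its degree is at least that of $\pi^*\cA$. Thus $\cO_X(1)$ is nef. Finally, $\cO_X(1)\otimes\pi^*\cA^{-1}$ has a nonzero section and $\cO_X(1)\otimes\pi^*\cA^s$ is ample for $s\gg0$. Hence $\cO_X(s+1)$ is the product of an ample and an effective line bundle, and $\cO_X(1)$ is big.
\end{proof}

Together with Proposition \ref{upper} (2), the next result proves Theorem \ref{MainT2}.

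\begin{thm}\label{RR}
Assume $k$ is not algebraic over a finite field, and let $f$ be a nullity function. There exist a smooth projective rational variety $X$ of Picard number three, a nef and big line bundle $L$ on $X$, and a polynomial $P\in\QQ[n]$ such that $h^0(X,L^n)=P(n)+f(n)$ for $n\gg0$.
\end{thm}
\begin{proof}
Theorem \ref{sections} with $p=0$ gives $Y\to C$, a nef and relatively ample line bundle $L_0$, and a coherent sheaf $\cG$ such that $h^0(Y,L_0^n)=0$ and $h^0(Y,\cG\otimes L_0^n)=f(n)$ for $n\gs1$. Let $Y'=\Spec_Y(\cO_Y\oplus\cG)$, where $\cG$ is an ideal of square zero, and let $L_1$ be the pullback of $L_0$. Then $L_1$ is nef and $h^0(Y',L_1^n)=f(n)$.

Since $L_1$ is ample relative to the curve $C$, relative Serre vanishing shows that $(Y',L_1)$ satisfies the hypothesis of Proposition \ref{smoothing}. Let $X$ be the resulting projective bundle and $L=\cO_X(1)$. For $n\gg0$, the powers $L^n$ and $L_1^n$ have the same higher cohomology. Therefore
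$$h^0(X,L^n)-\chi(X,L^n)=f(n)-\chi(Y',L_1^n),$$
and both Euler characteristics are polynomials in $n$.
\end{proof}

The ideals of Section \ref{idealSec} require $i$ to be large. If we allow $R$ to have an isolated singularity and we work up to polynomials, the same behavior appears for $i=0$ and for thickenings of smooth divisors.

\begin{cor}\label{epsilon}
Let $k$ and $f$ be as in Theorem \ref{RR}. There exist a standard graded normal domain $R$ with $\Proj R$ smooth, a homogeneous $R$-ideal $I$ such that $\Proj R/I$ is a smooth divisor, and a polynomial $P$ such that
$$\lambda(\HH{0}{\fm}{R/I^n})=P(n)+f(n)\qquad\text{for }n\gg0.$$
\end{cor}
\begin{proof}
Let $(X,L)$ be as in Theorem \ref{RR}, and set $X'=X\times\PP^1$ and $L'=L\boxtimes\cO$. Let $H$ be a high power of an ample line bundle on $X'$. Then $R=\oplus_j\HH{0}{}{X',H^j}$ is standard graded, and the bundles $H\otimes L'^{\pm1}$ are very ample. By Fujita's theorem, $L'^n\otimes H^j$ has no higher cohomology for $n\gs0$ and $j\gs1$.

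Since $k$ is infinite, we can choose a smooth divisor $D\in|H\otimes L'^{-1}|$. Let $I$ be generated by the subspace $\HH{0}{}{X',H^2(-D)}\cong\HH{0}{}{X',L'\otimes H}$ of $R_2$. This ideal defines $D$. The saturation of $I^n$ is $\HH{0}{}{X',L'^n\otimes H^j}$ in degree $n+j$, while $I^n$ is generated in degree $2n$. We count the contribution of each $j$ to $\lambda(\HH{0}{\fm}{R/I^n})$.

For $j<0$ there is none, because $L'^n\otimes H^j$ has negative degree on the fibers $\PP^1$. For $j=0$ the contribution is $h^0(X,L^n)$. The range $1\ls j<n$ contributes $\sum_{j=1}^{n-1}\chi(X',L'^n\otimes H^j)$, a polynomial in $n$. The range $j\gs n$ contributes the length of the $n$th strand of
$$Q=\bigoplus_{n,u\gs0}\HH{0}{}{X',(L'\otimes H)^n\otimes H^u}/(I^n)_{2n+u}.$$
As in Lemma \ref{filter}, $Q$ is finitely generated over the standard bigraded polynomial ring $\Sym R_1\otimes_k\Sym I_2$. It is $\fm$-torsion, hence killed by a power of $\fm$. So the length of its $n$th strand is a polynomial for $n\gg0$, and the conclusion follows from Theorem \ref{RR}.
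\end{proof}

Our constructions in polynomial rings rely on nilpotents, and they leave the following problem open.

\begin{question}
Does Theorem \ref{MainT1} remain true if $I$ is required to be prime? Which sequences occur when $R$ is a polynomial ring and $\Proj R/I$ is smooth?
\end{question}

\end{document}
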